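\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\Z{\mathbb{Z}}
\def\one{\mathbf{1}}
\def\tens{\otimes}
\def\rev{{\rm rev}}
\def\Hom{{\rm Hom}}
\def\Mod{{\rm Mod}}
\def\Irr{{\rm Irr}}
\def\coev{{\rm coev}}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\def\Rq{\medskip\refstepcounter{prop}\noindent\theprop. \emph{Remark.} }
\def\dem{\noindent\underline{Proof} : }
\def\fin{\hfill$\square$\medskip}

\begin{document}

\title{The action of the Torelli group on quantum representations in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf\underline{Abstract}}\end{center}

Let $\C$ be a unitary modular category and let $V_g(\C)$ be the associated quantum representation of the mapping class group in genus $g$. For large $g$, we determine the part of $V_g(\C)$ that factors through the symplectic group. It is spanned by the contributions of the \'etale algebras of $\C$ whose local modules form a pointed category, so it is made of representations on abelian theta functions. In particular, it is non zero exactly when $\C$ is Witt equivalent to a pointed category. This follows from a description of all the relations that Dehn twists in a large subsurface satisfy on an arbitrary subrepresentation. The same description gives the invariants of the Johnson kernel and of powers of Dehn twists, as well as the vectors with finite orbit. It also shows that invariants of the higher Johnson subgroups can only come from nilpotent categories.

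\section{Introduction}

Let $\C$ be a unitary modular category and let $\Mod_g$ be the mapping class group of a closed oriented surface of genus $g\geq3$. The Reshetikhin--Turaev construction gives a projective unitary representation $V_g(\C)$ of $\Mod_g$. If $\C$ is the category $\C(\mathfrak g,k)$ attached to a simple Lie algebra at level $k$, this is the space of generalized theta functions of level $k$. If $\C$ is pointed, i.e., if all its simple objects are invertible, it is a Weil representation, of the kind carried by abelian theta functions. In that case the Torelli group $\mathcal I_g=\ker(\Mod_g\to{\rm Sp}_{2g}(\Z))$ acts trivially.

A connected \'etale algebra $B$ in $\C$ defines a smaller modular category $\C_B^0$, its category of local modules, and an equivariant map $\pi_B:V_g(\C)\to V_g(\C_B^0)$. We set
\begin{equation}\label{VB}
V_B=(\ker\pi_B)^\perp\subseteq V_g(\C).
\end{equation}
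This is a non zero subrepresentation, and it embeds in $V_g(\C_B^0)$. If $\C_B^0$ is pointed, $V_B$ is an abelian piece of a possibly non abelian theory. The problem we consider is whether $V_g(\C)$ has other pieces on which a mapping class acts only through its action on homology.

\medskip

For the whole space, [CNW] showed that the Torelli groups act trivially in all genera only for pointed categories. For the ${\rm SO}(3)$ theories at a prime $p\geq 5$, the density theorem of [LW] excludes invariant vectors (see [DGS] for extensions). In general, however, $V_g(\C)$ is reducible ([AF]; see also [RR]), and these results say nothing about its summands.

For the full mapping class group, it is conjectured in [Ba], and assumed in [DS], that the invariant vectors in large genus are spanned by the states of Lagrangian algebras. When $\C$ is the double of a finite group, this amounts to the stable classification of its free actions on surfaces ([Li], [DT]).

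Our main result is the following (Theorem \ref{torelli}).

\medskip

\noindent{\bf Theorem }{\it Let $\C$ be a unitary modular category. For all sufficiently large $g$, the largest subrepresentation of $V_g(\C)$ on which $\mathcal I_g$ acts by scalars is the sum of the $V_B$ such that $\C_B^0$ is pointed. It is non zero if and only if $\C$ is Witt equivalent to a pointed modular category.}

\medskip

We deduce it from a statement about an arbitrary subrepresentation $U\subseteq V_g(\C)$ (Theorem \ref{branch}). There is an integer $g_0$, depending only on $\C$, with the following property: the Dehn twists in a subsurface of genus $g-g_0$ satisfy on $U$ exactly the relations that they satisfy in the theories $\C^0_B$, for a suitable set of algebras $B$. Section 5 applies this to the Torelli group, the Johnson subgroups, powers of Dehn twists and finite orbits. The conjecture of [Ba] is the special case of the relation $T_\gamma=1$. We obtain no explicit value of $g_0$.

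The proof assembles the coinvariants in all genera into a graded ring. This idea comes from the ring of components of Hurwitz spaces in [EVW]. Here the ring is a commutative algebra in a braided category, and we control it with a polynomial identity, found by Regev's comparison of exponential and factorial growth [Re].

\section{Quantum representations}

\subsection{Preliminaries}

We refer to [Tu], [BK] and [Ly] for the material of this subsection and the next. All our modular categories are defined over $\mathbb C$ and have positive dimensions. We write $d_X$ for the dimension, $\theta$ for the twist, $c$ for the braiding and $c^2$ for the double braiding, and we set
$$D=\Big(\sum_{X\in\Irr\,\C}d_X^2\Big)^{1/2},\qquad L=L_\C=\bigoplus_{X\in\Irr\,\C}X\tens X^*.$$
The adjoint subcategory $\C_{\rm ad}$ is the fusion subcategory generated by $L$.

Let $\Sigma_{g,1}$ be the surface of genus $g$ with one boundary component and let $\Mod_{g,1}$ be its mapping class group. With boundary label $Y$, its space of states is $\Hom(Y,L^{\tens g})$. In particular $V_g(\C)=\Hom(\one,L^{\tens g})$. The summand $\one\tens\one^*$ of $L$ defines the \emph{vacuum vector} of $V_g(\C)$.

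A simple closed curve $\gamma$ in $\Sigma_{g,1}$ decomposes $L^{\tens g}$ according to the label $X$ of $\gamma$. Let $T_\gamma$ be the automorphism equal to $\theta_X$ on the corresponding summand. The Dehn twist about $\gamma$ acts projectively as $T_\gamma$.

To avoid keeping track of scalars, we let $\mathbb T_h$ be the group algebra of the free group on the isotopy classes of simple closed curves in $\Sigma_{h,1}$. It acts on $L_\C^{\tens h}$ for every $\C$. For $g\geq h$, the inclusion $\Sigma_{h,1}\subseteq\Sigma_{g,1}$ makes it act on $L^{\tens h}\tens L^{\tens(g-h)}$ through the first factor.

In a Deligne product, $T_\gamma$ acts as $T_\gamma\boxtimes T_\gamma$. If $\C$ is unitary, the $T_\gamma$ are unitary on $V_g(\C)$, and $V_g(\C^\rev)$ is the conjugate representation.

A modular category is \emph{anomaly free} if $\sum d_X^2\theta_X=D$. This holds for Drinfeld centers, in particular for $\C\boxtimes\C^\rev$. The $T_\gamma$ then define a linear action of $\Mod_{g,1}$ on $L^{\tens g}$.

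\subsection{Handlebodies}\label{hoops}

Let $\D$ be anomaly free. We draw ribbon graphs in a box, and call the face nearest to the reader the ceiling. Remove from the box $g$ unknotted and unlinked tubes with both ends on the ceiling; we call them \emph{hoops}. The result is a handlebody. The ceiling and the tubes form a copy of $\Sigma_{g,1}$, and the rest of the boundary is a disc.

A ribbon graph in this handlebody, with source $P$ and target $Q$, defines a morphism $P\to L^{\tens g}\tens Q$. To obtain it, cut the strands passing through each hoop and pull the cut ends to the left, above the rest of the graph. We use three standard facts.
\begin{enumerate}
\item[(H1)] A mapping class that extends to the handlebody acts by moving ribbon graphs. Examples are the twist about a curve bounding a disc, the slide of one hoop along another, and the exchange of two hoops, which acts as $c_{L,L}$.
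\item[(H2)] The group $\Mod_{g,1}$ is generated by the $g$ copies of $\Mod_{1,1}$ and by $g-1$ twists that act as $\theta_{X_i^*\tens X_{i+1}}$ on $X_1\tens X_1^*\tens\dots\tens X_g\tens X_g^*$ (Lickorish's generators).
\item[(H3)] Morphisms $z:L\to B$ correspond to natural families $\zeta_X:X\to B\tens X$, by $\zeta_X=(z\tens1)(1_X\tens\coev)$. The action of $\Mod_{1,1}$ on such families is generated by $\zeta_X\mapsto\zeta_X\theta_X$ and by
$$(S\zeta)_X=\frac1D\sum_{Y\in\Irr\,\D}d_Y\cdot(\text{a $Y$-loop around the strand $X$, carrying the coupon }\zeta_Y).$$
\end{enumerate}

Suppose that $B$ is a commutative algebra in $\D$. Its left modules form a monoidal category $\D_B$, and the free module functor $F(X)=B\tens X$ is monoidal; $B$-strands pass above all the others. Given $z:L\to B$, we denote by $Z_X$ the $B$-linear endomorphism of $F(X)$ that extends $\zeta_X$. We denote by $z^{(g)}:L^{\tens g}\to B$ the product of $g$ copies of $z$.

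With these conventions, applying $z^{(g)}$ to a graph with $g$ hoops means evaluating the graph in $\D_B$, with each hoop replaced by a coupon $Z$. We say that $z$ is \emph{admissible} if $z^{(g)}$ is $\Mod_{g,1}$-invariant for every $g$.

\subsection{\'Etale algebras}

An algebra $B$ in a modular category $\C$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\dim\Hom(\one,B)=1$. For a connected \'etale algebra, the following facts can be found in [KO] and [DMNO], Sections 3 and 4.

One has $\theta_B=1$, and $\C_B$ is a spherical fusion category with dimensions $d(M)=d_M/d_B$. A module $M$ is local if and only if $\theta_M$ is $B$-linear. The local modules form a modular category $\C_B^0$ with twist $\theta$ and global dimension $D^2/d_B^2$. The connected \'etale algebras of $\C_B^0$ are those of $\C$ that contain $B$. The algebra $B$ is \emph{Lagrangian} if $d_B=D$. In that case every local module is a sum of copies of $B$, and $\C$ is a Drinfeld center.

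Set $\E=\C_B^0$ and let $F^0(X)$ be the largest local summand of $F(X)$. The projections $X\to F(X)\to F^0(X)$ and the structure maps of the coend $L_\E$ give morphisms
$$X\tens X^*\to F^0(X)\tens_BF^0(X)^*\to L_\E,$$
hence a morphism $\pi_B:L_\C\to L_\E$ in $\C$. Let $\pi_B^{(g)}:L_\C^{\tens g}\to L_\E^{\tens g}$ be its tensor power, the right hand side being computed in $\E$. Applying $\Hom(\one,-)$ gives the map $\pi_B$ of (\ref{VB}). It sends the vacuum vector to the vacuum vector.

If $A$ is Lagrangian, then $L_\E=A$ and we write $z_A:L\to A$ for $\pi_A$. The corresponding $Z_X$ is the projection of $F(X)$ onto the sum of its submodules isomorphic to $A$.

\begin{lem}\label{trans}
(1) The image of $\pi_B^{(g)}$ generates $L_\E^{\tens g}$ as a $B$-module.

(2) If $A$ is a connected \'etale algebra containing $B$, then $\pi_A=\pi_{A/B}\circ\pi_B$, where $A/B$ denotes $A$ viewed as an algebra in $\E$.
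\end{lem}
\dem (1) Every simple object $M$ of $\E$ is a summand of some $F(X)$, so $F(X\tens X^*)$ maps onto $M\tens_BM^*$. Thus $F(L_\C)\to L_\E$ is onto, and so are its tensor powers.

(2) A local $A$-module $M$ is local over $B$. If $Q$ is a simple non local $B$-module, then $\Hom_A(A\tens_BQ,M)=\Hom_B(Q,M)=0$. Hence the projection of $A\tens X$ onto its local part factors through $A\tens_BF^0(X)$.\fin

The next lemma is the known modular invariance of Lagrangian algebras (compare [KR], Theorem 3.4).

\begin{lem}\label{lagadm}
If $A$ is a Lagrangian algebra, then $z_A$ is admissible.
\end{lem}
\dem We check the generators of (H2). The objects $F^0(X_i)$ and $F^0(X_i^*)\tens_AF^0(X_{i+1})$ are sums of copies of $A$, so their twist is the identity. By naturality of $\theta$, the morphism $z_A^{(g)}$ is invariant under $\theta_{X_i}$ and $\theta_{X_i^*\tens X_{i+1}}$.

It remains to treat $S$. Let $\Delta$ be the bimodule section of the multiplication $m$ of $A$. For $Y$ simple, choose dual bases $f_i:Y\to A$ and $f^i:A\to Y$. The $A$-linear map $m(1\tens f_jf^i)\Delta$ is the scalar $\delta_{ij}d_Y/d_A$. Therefore
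$$\zeta_Y=\frac{d_A}{d_Y}\sum_i(1\tens f^i)\,\Delta\,f_i.$$
Since $d_A=D$ and $\sum_{Y,i}f_if^i=1_A$, the morphism $(S\zeta)_X$ is an $A$-loop around $X$ carrying the coupon $\Delta$. Its $A$-linear extension is the projection of $F(X)$ onto its local part ([KO], Lemma 4.3), which is $Z_X$.\fin

For a modular category $\E$, let $K=\bigoplus X\boxtimes X^*$ be the canonical Lagrangian algebra of $\E\boxtimes\E^\rev$. Its free module functor identifies with $\tens:\E\boxtimes\E^\rev\to\E$.

\begin{lem}\label{perfect}
Let $Y$ be a subobject of $L_\E^{\tens g}$. If $z_K^{(g)}$ vanishes on $Y\boxtimes L_{\E^\rev}^{\tens g}$, then $Y=0$.
\end{lem}
\dem By adjunction, $z_K^{(g)}$ is a pairing $L_\E^{\tens g}\tens L_{\E^\rev}^{\tens g}\to\one$ in $\E$. For $X$ and $X'$ simple, $Z_{X\boxtimes X'}$ is the projection of $X\tens X'$ onto its trivial summand. It is zero unless $X'\cong X^*$, and it is then $d_X^{-1}\,\coev\circ{\rm ev}$. So the pairing is diagonal with respect to the summands $X_1\tens X_1^*\tens\dots\tens X_g\tens X_g^*$. On each of them it is, up to a non zero scalar and a ribbon braid, the evaluation pairing with the dual object. It is therefore perfect.\fin

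\begin{prop}\label{equiv}
For every connected \'etale algebra $B$, the morphism $\pi_B^{(g)}$ commutes with $\mathbb T_g$.
\end{prop}
\dem View $K$ as an algebra $A$ of $\C\boxtimes\E^\rev$ containing $B\boxtimes\one$. It is Lagrangian, and $z_A^{(g)}=z_K^{(g)}\circ(\pi_B^{(g)}\boxtimes1)$ by Lemma \ref{trans}. Lemma \ref{lagadm}, applied to $A$ and to $K$, gives
$$z_K^{(g)}\circ\big((\pi_B^{(g)}T_\gamma-T_\gamma\pi_B^{(g)})\boxtimes T_\gamma\big)=0.$$
As $z_K^{(g)}$ is $B$-linear, we can apply Lemma \ref{perfect} to the $B$-submodule generated by the image of $\pi_B^{(g)}T_\gamma-T_\gamma\pi_B^{(g)}$.\fin

\section{The algebra of coinvariants}

In this section, $\D$ is an anomaly free modular category. Let $R_g$ be the largest quotient of $L^{\tens g}$ on which $\Mod_{g,1}$ acts trivially. Then
$$R=\bigoplus_{g\geq0}R_g$$
is a quotient of the tensor algebra of $L$, in the category of ind-objects of $\D$. It is commutative by (H1). Algebra morphisms $R\to B$ correspond to admissible morphisms $L\to B$. We denote by $u:\one\to R_1$ the class of an empty hoop, and also its image in any quotient of $R$.

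\subsection{A Nullstellensatz}

We quote two results.
\begin{itemize}
\item[--] An algebra in a fusion category over $\mathbb C$ that has no non zero nilpotent ideal has a semisimple category of modules, hence is separable ([CST]).
\item[--] If a finitely generated $\mathbb C$-algebra satisfies a polynomial identity, its simple modules are finite dimensional (Amitsur--Procesi) and its Jacobson radical is nilpotent (Razmyslov--Kemer--Braun). See [Ro], Section 6.3.
\end{itemize}

\begin{lem}\label{null}
Let $Q$ be a commutative ind-algebra of $\D$, generated by an object of $\D$. If only finitely many ideals of $Q$ have a connected \'etale quotient, then $Q$ has finite length.
\end{lem}
\dem Let $G$ be the sum of the simple objects of $\D$, and set
$$\mathfrak A={\rm End}_Q(Q\tens G)=\Hom(G,Q\tens G).$$
The module $Q\tens G$ is a compact projective generator. Hence $M\mapsto\Hom(G,M)$ is an equivalence between $Q$-modules and right $\mathfrak A$-modules.

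Let $W$ generate $Q$. By semisimplicity, a morphism $G\to W^{\tens n}\tens G$ is a sum of composites of $n$ morphisms $G\to W\tens G$. Thus $\mathfrak A$ is finitely generated.

Set $Y=G\tens G^*$ and let $t:G\to Y\tens G$ be given by the coevaluation. Any elements $a_1,\dots,a_n$ of $\mathfrak A$ can be written $a_i=(f_i\tens1)t$ with $f_i:Y\to Q$. Lift a permutation $\sigma$ to a braid. The commutativity of $Q$ gives
$$a_{\sigma(1)}\cdots a_{\sigma(n)}=\big(m(f_1\tens\dots\tens f_n)\tens1\big)\circ t_\sigma,$$
where $t_\sigma\in\Hom(G,Y^{\tens n}\tens G)$ does not depend on the $f_i$. The dimension of this space grows at most exponentially with $n$. For large $n$, the $n!$ morphisms $t_\sigma$ are therefore linearly dependent, and $\mathfrak A$ satisfies a polynomial identity.

Consequently, a simple $Q$-module $M$ has finite length in $\D$. Let $Q'$ be the image of $Q$ in $M\tens M^*$. A nilpotent ideal of $Q'$ kills $M$, so it is zero. Hence $Q'$ is \'etale, and it is connected because it has a faithful simple module. By hypothesis, there are finitely many such quotients, and each has finitely many simple modules.

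The radical $\mathfrak r$ of $\mathfrak A$ thus has finite codimension. It is then a finitely generated ideal, so each $\mathfrak r^i/\mathfrak r^{i+1}$ is finite dimensional. As $\mathfrak r$ is nilpotent, $\mathfrak A$ is finite dimensional.\fin

\subsection{Handle slides}

\begin{lem}\label{slide}
Let $B$ be a quotient of $R$ of finite length and let $z:L\to B$ be the corresponding morphism.

(1) The $Z_X$ commute with all $B$-linear maps between free modules.

(2) One has $Z_X^2=uZ_X$ and $Z_X\circ F(\theta_X)=Z_X$.

(3) If $B$ is connected \'etale, then $\sum_{X\in\Irr\,\D}d_X\,{\rm tr}(Z_X)=Du$, the trace being taken in $\D_B$.
\end{lem}
\dem Take two parallel strands $X$ and $Y$, each passing through its own hoop. Slide the left end of the second hoop along the first one. We obtain a hoop around both strands, which can be placed just before or just after the first hoop. By (H1) and admissibility,
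\begin{equation}\label{eqslide}
Z_{X\tens Y}\circ(Z_X\tens1)=Z_X\tens Z_Y=(Z_X\tens1)\circ Z_{X\tens Y}
\end{equation}
in $\D_B$. Taking $Y=\one$ gives $Z_X^2=uZ_X$. The second relation of (2) is the invariance under a twist. Assertion (3) is the equality $(S\zeta)_\one=\zeta_\one$.

Let us prove (1). By construction, $Z$ commutes with $F(f)$ for every morphism $f$ of $\D$. Let $\hat z:F(L)\to B$ be the $B$-linear extension of $z$. On $F(X\tens X^*)$ it equals $F({\rm ev})\circ(Z_X\tens1)$. By (\ref{eqslide}), $Z_{X\tens X^*\tens Y}$ commutes with $Z_X\tens1\tens1$. Hence $Z$ commutes with $\hat z\tens1:F(L\tens Y)\to F(Y)$.

Now $z$ generates $B$ and $\D$ is semisimple. So every $B$-linear map $F(X)\to F(Y)$ is a sum of maps of the following form: some $F(f)$ with $f:X\to L^{\tens n}\tens Y$, followed by $n$ maps $\hat z\tens1$. This proves (1).\fin

If $B$ is connected \'etale, (1) says that $Z$ is an endomorphism of the identity functor of $\D_B$. It then acts by a scalar $Z_M$ on each simple module $M$.

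\begin{lem}\label{points}
The map that sends a Lagrangian algebra $A$ to the subalgebra $B_A$ generated by the image of $z_A$ is a bijection between the isomorphism classes of Lagrangian algebras and the connected \'etale quotients of $R/(u-1)$.
\end{lem}
\dem Let $B$ be such a quotient. By Lemma \ref{slide}, each $Z_M$ is $0$ or $1$. Let $\mathcal S$ be the set of simple modules with $Z_M=1$. It contains $B$. By (\ref{eqslide}), it contains every simple summand of $M\tens_BM'$ for $M,M'$ in $\mathcal S$. So $\mathcal S$ spans a fusion subcategory of $\D_B$.

Let $M\in\mathcal S$ and let $X$ be a simple subobject of $M$ in $\D$. Then $M$ is a summand of $F(X)$, so $Z_X\neq0$ and $\theta_X=1$. Therefore $\theta_M=1$, and $M$ is local. Our subcategory of $\D_B^0$ has trivial twist and positive dimensions. It is thus symmetric, and equivalent to ${\rm Rep}(\Gamma)$ for a finite group $\Gamma$ ([De]). Let $A\supseteq B$ be its algebra of functions on $\Gamma$.

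We have ${\rm tr}(Z_X)=\sum_{M\in\mathcal S}\dim\Hom(X,M)\,d(M)$, so Lemma \ref{slide}.(3) reads
$$D=\sum_{M\in\mathcal S}d_M\,d(M)=d_B\sum_{M\in\mathcal S}d(M)^2=d_A.$$
Hence $A$ is Lagrangian. For a simple $B$-module $M$, one has $\Hom_A(A\tens_BM,A)=\Hom_B(M,A)$. This space is zero if $M\notin\mathcal S$, whereas $A\tens_BM\cong A^{\oplus d(M)}$ if $M\in\mathcal S$. So $A\tens_BZ$ is the projection that defines $z_A$. It follows that $z=z_A$ and $B=B_A$.

Conversely, let $A'$ be Lagrangian. By Lemma \ref{lagadm}, $B=B_{A'}$ is a quotient of $R/(u-1)$. A nilpotent ideal of $B$ generates a nilpotent ideal of $A'$, so it is zero. Thus $B$ is connected \'etale. The same adjunction shows that a simple $B$-module occurs in $A'$ only if it belongs to $\mathcal S$. Therefore $A'$ is a connected \'etale algebra of dimension $|\Gamma|$ in ${\rm Rep}(\Gamma)$, and $A'\cong A$.\fin

\subsection{Stabilization}

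\begin{prop}\label{stab}
There are finitely many Lagrangian algebras $A$ in $\D$ up to isomorphism. There is an integer $g_0\geq1$ such that, for every $g\geq g_0$, the morphisms $z_A^{(g)}$ induce an isomorphism
$$R_g\xrightarrow{\ \sim\ }\bar R:=\prod_AB_A.$$
\end{prop}
\dem In a connected \'etale quotient of $R/uR$, one has $Z_M^2=0$ for every simple $M$, hence $z=0$. The only such quotient is therefore $R_0$, and $R/uR$ has finite length by Lemma \ref{null}. So $u:R_g\to R_{g+1}$ is onto for large $g$. The lengths of the $R_g$ are then non increasing, and $u$ is an isomorphism from some $g_0$ on. The algebra $Q=R/(u-1)$ is the direct limit of the $R_g$. Thus $R_g\cong Q$ for $g\geq g_0$.

By Lemma \ref{points}, it remains to show that $Q$ is \'etale. Let $N$ be its largest nilpotent ideal, so that $Q/N$ is \'etale. Set $B=Q/N^2$, with its morphism $z:L\to B$. Since $Q/N$ is separable, the square zero extension $B\to Q/N$ has an algebra section $s$. Let $z'$ be the composite
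$$L\xrightarrow{\ z\ }B\to Q/N\xrightarrow{\ s\ }B.$$
The endomorphisms $Z_X$ and $Z'_X$ of $B\tens X$ are idempotent, by Lemma \ref{slide}.(2) applied to $B$ and to $Q/N$. They commute, by Lemma \ref{slide}.(1). They are congruent modulo $N$, so their difference is nilpotent. Two commuting idempotents with nilpotent difference are equal, so $z=z'$. As $z$ generates $B$, the section $s$ is onto. Hence $N=N^2$, and $N=0$.\fin

Let $\varepsilon_A:B_A\to\one$ be the projection onto the unit. By the proposition, for $g\geq g_0$ the $\varepsilon_A\circ z_A^{(g)}$ form a basis of the invariant linear forms on $V_g(\D)$.

\section{Restricting a subrepresentation to a subsurface}

From now on, $\C$ is unitary, $\D=\C\boxtimes\C^\rev$, and $g_0$ is the integer given by Proposition \ref{stab} for $\D$. By Proposition \ref{equiv}, each $V_B$ is a subrepresentation of $V_g(\C)$, and $\pi_B$ embeds it in $V_g(\C_B^0)$ compatibly with the $T_\gamma$. It is non zero because $\pi_B$ does not kill the vacuum vector.

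We need the description of the Lagrangian algebras $A$ of $\D$, which follows from [DNO], Theorem 3.6, by comparing dimensions. Set $B=A\cap\C$, $B'=A\cap\C^\rev$ and $\E=\C_B^0$. Then there is a braided equivalence $(\C^\rev)^0_{B'}\cong\E^\rev$ under which $A/(B\boxtimes B')$ becomes the canonical algebra $K$ of $\E\boxtimes\E^\rev$. By Lemma \ref{trans}.(2),
\begin{equation}\label{factor}
z_A^{(h)}=z_K^{(h)}\circ\big(\pi_B^{(h)}\boxtimes\pi_{B'}^{(h)}\big)\qquad\text{for every }h.
\end{equation}
We let $\mathcal B$ be the finite set of the algebras $A\cap\C$.

\begin{theo}\label{branch}
Let $g\geq g_0$ and let $U$ be a subrepresentation of $V_g(\C)$. There is a subset $\mathcal B(U)$ of $\mathcal B$ with the following properties.

(1) $U\subseteq\sum_{B\in\mathcal B(U)}V_B$.

(2) For $h\leq g-g_0$, an element $a$ of $\mathbb T_h$ kills $U$ if and only if it acts as zero on $L_{\C_B^0}^{\tens h}$ for every $B$ in $\mathcal B(U)$.
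\end{theo}
\dem Let $P$ be the orthogonal projection onto $U$. It commutes with the $T_\gamma$. Hence $f(v\tens\bar w)=\langle Pv,w\rangle$ is an invariant linear form on $V_g(\D)=V_g(\C)\tens\overline{V_g(\C)}$, that is, an invariant morphism $L_\D^{\tens g}\to\one$. By Proposition \ref{stab},
$$f=\sum_{A\in I}c_A\;\varepsilon_A\circ z_A^{(g)}$$
for a set $I$ of Lagrangian algebras and non zero scalars $c_A$. We set $\mathcal B(U)=\{A\cap\C\mid A\in I\}$.

(1) Suppose that $\pi_B(v)=0$ for all $B$ in $\mathcal B(U)$. By (\ref{factor}), $f(v\tens\bar w)=0$ for all $w$, so $v\in U^\perp$. Taking orthogonal complements gives (1).

(2) The ``if'' part follows from (1) and Proposition \ref{equiv}. Suppose that $aU=0$. Then $Pa=aP=0$, so
$$f\circ\big((a\boxtimes1)\tens1\big)=0\qquad\text{on }L_\D^{\tens h}\tens L_\D^{\tens(g-h)}.$$
Let $J\subseteq\bar R$ be the image of $(z_A^{(h)})_A\circ(a\boxtimes1)$. Because $g-h\geq g_0$, the object $L_\D^{\tens(g-h)}$ maps onto $\bar R$. So the form $\sum_{A\in I}c_A\varepsilon_A$ vanishes on the ideal $J\bar R$.

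An ideal of $\bar R$ is the product of some of its factors, and our form does not vanish on $B_A$ when $A\in I$. Therefore
$$z_A^{(h)}\circ(a\boxtimes1)=0\qquad\text{for every }A\in I.$$
Fix $A$ in $I$ and let $a_\E$ denote the action of $a$ on $L_\E^{\tens h}$. By (\ref{factor}) and Proposition \ref{equiv}, the morphism $z_K^{(h)}\circ(a_\E\boxtimes1)$ vanishes on the image of $\pi_B^{(h)}\boxtimes\pi_{B'}^{(h)}$. It is $B\boxtimes B'$-linear, so it is zero by Lemma \ref{trans}.(1). Lemma \ref{perfect}, applied to the image of $a_\E$, gives $a_\E=0$.\fin

\Rq The integer $g_0$ depends neither on $h$ nor on $a$. This is what will allow us to treat finite orbits, where the relations are not known in advance.

\section{Computing the invariants}

\subsection{The Torelli group}

For $g\geq3$, the group $\mathcal I_g$ is generated by bounding pair maps ([Jo]). These act as $T_\gamma T_\delta^{-1}$, where $\gamma$ and $\delta$ are disjoint non separating curves that together bound a subsurface.

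\begin{theo}\label{torelli}
Let $g\geq g_0+2$ and let $V^{\rm ab}$ be the sum of the $V_B$ such that $\C_B^0$ is pointed. Then $V^{\rm ab}$ is the space of vectors fixed by $T_\gamma T_\delta^{-1}$ for all bounding pairs. It contains every subrepresentation on which $\mathcal I_g$ acts by scalars. It is non zero if and only if $\C$ is Witt equivalent to a pointed modular category.
\end{theo}
\dem In a pointed theory, the two curves of a bounding pair carry the same label, so $T_\gamma=T_\delta$. Hence $V^{\rm ab}$ consists of fixed vectors. The fixed vectors form a subrepresentation on which $\mathcal I_g$ acts by scalars. So it suffices to show that any such subrepresentation $U$ lies in $V^{\rm ab}$.

Choose a bounding pair $(\gamma,\delta)$ that cuts $\Sigma_{2,1}$ into a pair of pants and a torus with two holes. For some scalar $\lambda$, the element $T_\gamma-\lambda T_\delta$ kills $U$. Let $B\in\mathcal B(U)$ and $\E=\C_B^0$. By Theorem \ref{branch}, $T_\gamma=\lambda T_\delta$ on $L_\E^{\tens2}$.

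We check that this forces $\E$ to be pointed (compare [CNW]). The label on the boundary of $\Sigma_{2,1}$ is arbitrary, so a pair of labels $(X,Y)$ occurs on $(\gamma,\delta)$ as soon as $X\subseteq Y\tens L_\E$. For all these pairs, $\theta_X=\lambda\theta_Y$. The pair $(\one,\one)$ gives $\lambda=1$. The pairs $(X,\one)$ then give $\theta_{L_\E}=1$, and the general pair gives $c^2_{Y,L_\E}=1$ for every $Y$. By modularity, $L_\E$ is a multiple of $\one$, so $\E$ is pointed. Theorem \ref{branch}.(1) now shows that $U\subseteq V^{\rm ab}$.

Finally, $V^{\rm ab}\neq0$ if and only if some $\C_B^0$ is pointed. Each $\C_B^0$ is Witt equivalent to $\C$. For $B$ maximal, it is the unique completely anisotropic category in this Witt class ([DMNO], Section 5). If the class contains a pointed category, this representative is a category of local modules in it, hence pointed.\fin

\begin{cor}
For all sufficiently large $g$, the group $\mathcal I_g$ acts irreducibly on $V_g(\C)$ if and only if $\Mod_g$ does and $\one$ is the only invertible object of $\C$.
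\end{cor}
\dem We may assume that $\Mod_g$ acts irreducibly. By Proposition \ref{stab}, the canonical algebra $K$ is then the only Lagrangian algebra of $\D$. For any connected \'etale algebra $E$ of $\D$, the category $\D_E^0$ is Witt trivial, so it has a Lagrangian algebra. Thus $E$ is a subalgebra of $K$.

By [DMNO], Theorem 4.10, the \'etale subalgebras $E$ of $K$ correspond to the fusion subcategories $\mathcal F$ of $\C$, and $\D_E^0$ is the center of $\mathcal F$. As $\mathcal F$ is braided, its center is pointed if and only if $\mathcal F$ is. Theorem \ref{torelli}, applied to $\D$, shows that the commutant of $\mathcal I_g$ is the sum of the $V_E$ with $\mathcal F$ pointed.

If $\mathcal F$ is trivial, $V_E$ is the line of scalars. Otherwise, $\pi_E(V_E)$ contains the vacuum vector of a non trivial modular category. This vector is not $\Mod_g$-invariant, so $V_E$ contains a non scalar operator.\fin

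\begin{cor}
Let $\mathfrak g$ be a simple Lie algebra. For all but finitely many levels $k$, and for $g$ large in terms of $k$, no non zero subrepresentation of $V_g(\C(\mathfrak g,k))$ factors projectively through ${\rm Sp}_{2g}(\Z)$.
\end{cor}
\dem For large $k$, every connected \'etale algebra $B$ of $\C=\C(\mathfrak g,k)$ is a sum of invertible objects ([Ga], Main Theorem). Their number is at most the order $n$ of the center of the simply connected group. For $X$ simple in $\C_{\rm ad}$, the module $F(X)$ is local and $\dim{\rm End}(F(X))\leq n$. If $\C_B^0$ were pointed, we would get $d_X\leq n$. This fails for the adjoint representation when $k$ is large, since its dimension tends to $\dim\mathfrak g>n$.\fin

\Rq For $\mathfrak{sl}_2$, the list of \'etale algebras in [KO] shows that $V^{\rm ab}\neq0$ exactly at the levels $k=1$ and $k=4$.

\subsection{The Johnson subgroups}

The Johnson kernel is the subgroup generated by the twists about separating curves.

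\begin{theo}\label{kernel}
For $g\geq g_0+2$, the largest subrepresentation of $V_g(\C)$ on which the Johnson kernel acts by scalars is the sum of the $V_B$ such that $(\C_B^0)_{\rm ad}$ has trivial twist.
\end{theo}
\dem On a closed surface, the label of a separating curve lies in the adjoint subcategory. So separating twists act trivially on the sum in question.

Conversely, let them act by scalars on $U$, and let $\E=\C_B^0$ with $B\in\mathcal B(U)$. Apply Theorem \ref{branch} to the boundaries of $\Sigma_{1,1}$ and $\Sigma_{2,1}$. We find that $\theta_{L_\E}$ and $\theta_{L_\E\tens L_\E}$ are scalars. They equal $1$, since both objects contain $\one$. Hence $c^2_{L_\E,L_\E}=1$, and the twist is trivial on every tensor power of $L_\E$.\fin

Write $\Gamma_j$ for the terms of the lower central series, with $\Gamma_1G=G$. The $n$-th Johnson subgroup $J_n$ is the kernel of the outer action of $\Mod_g$ on $\pi_1/\Gamma_{n+1}\pi_1$; thus $J_1=\mathcal I_g$. A category $\E$ is \emph{nilpotent of class at most $n$} if $\E^{(n)}$ is trivial, where $\E^{(0)}=\E$ and $\E^{(i+1)}=(\E^{(i)})_{\rm ad}$. Let $P_m$ be the pure braid group on $m$ strands.

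\begin{lem}\label{nilp}
Let $\E$ be a modular category. If $\Gamma_{n+1}P_{2n+2}$ acts trivially on every tensor product of $2n+2$ objects, then $\E$ is nilpotent of class at most $n$.
\end{lem}
\dem Let $F_m\subseteq P_{m+1}$ be the kernel of the map that forgets the first strand. Say that $X$ has property $(j,m)$ if $\Gamma_jF_m$ acts trivially on $X\tens Y_1\tens\dots\tens Y_m$ for all objects $Y_i$. This property passes to summands. We claim that if $X$ is simple and has property $(j+1,m+2)$, then $X\tens X^*$ has property $(j,m)$.

Let $w\in\Gamma_jF_{m+1}$ act on $X\tens N$, where $N$ is a product of $m+1$ objects. Add a strand $Y$ on the left. The commutator of $1_Y\tens w$ and $c^2_{Y,X}\tens1_N$ is conjugate to an element of $\Gamma_{j+1}F_{m+2}$ whose first strand is labelled $X$. It therefore acts trivially.

Bend the strand $Y$ and sum over all simple $Y$. The double braidings give a morphism $X\to L\tens X$. Because the Hopf pairing on $L$ is non degenerate, this morphism differs from $\delta=1_X\tens\coev:X\to(X\tens X^*)\tens X$ by an automorphism of $L$. Hence
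$$(1_{X\tens X^*}\tens w)(\delta\tens1_N)=(\delta\tens1_N)\,w.$$
Composing with the evaluation on $X^*\tens X$, we obtain $w=1_X\tens w'$ for some endomorphism $w'$ of $N$.

Now let $v\in\Gamma_jF_m$ and let $\tilde v\in\Gamma_jP_{m+2}$ be obtained by doubling its first strand. We can write $\tilde v=w\cdot(1\tens v)$, where $w$ belongs to $F_{m+1}\cap\Gamma_jP_{m+2}$. This group equals $\Gamma_jF_{m+1}$ by [FR]. By the above, $\tilde v$ acts on $X\tens X^*\tens Y_1\tens\dots\tens Y_m$ as $1_X\tens v'$ for some $v'$. Naturality with respect to $\coev:\one\to X\tens X^*$ gives $(1_X\tens v')(\coev\tens1)=\coev\tens1$. So $v'=1$, which proves the claim.

Let $\mathcal X_0=\Irr\,\E$, and let $\mathcal X_{i+1}$ be the set of simple summands of the $X\tens X^*$ with $X\in\mathcal X_i$. Since $\E$ is braided, $\mathcal X_i$ generates $\E^{(i)}$. By induction, its elements have property $(n+1-i,\,2n+1-2i)$. The elements of $\mathcal X_n$ thus have trivial double braiding with every object, so they are trivial.\fin

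\begin{theo}\label{johnson}
Let $n\geq1$ and $g\geq g_0+2n+2$. A subrepresentation of $V_g(\C)$ on which $J_n$ acts by scalars is contained in the sum of the $V_B$ such that $\C_B^0$ is nilpotent of class at most $n$.
\end{theo}
\dem Set $h=2n+2$. Cut $\Sigma_{h,1}$ along its $h$ meridians, and consider a disc with $h$ holes that contains one side of each meridian. Its mapping class group is the framed pure braid group $P_h\times\Z^h$.

The image of $\Gamma_{n+1}P_h$ lies in $J_n$ (this is Oda's embedding, see [GH]). Indeed, a pure braid conjugates each meridian by its longitude and multiplies the dual generator by it, and the longitudes of an element of $\Gamma_{n+1}P_h$ lie in $\Gamma_{n+1}\pi_1$.

Let $U$ be as in the statement and $\E=\C_B^0$ with $B\in\mathcal B(U)$. Write $\beta\in\Gamma_{n+1}P_h$ as a word in twists about curves of the disc. On the summand of $L_\E^{\tens h}$ with labels $X_1,\dots,X_h$, this word acts as the braid $\beta$ on the strands $X_1,\dots,X_h$, tensored with the identity of the dual strands. By Theorem \ref{branch}, it is a scalar on $L_\E^{\tens h}$. Taking all the $X_i$ trivial shows that the scalar is $1$. We conclude with Lemma \ref{nilp}.\fin

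\subsection{Powers of Dehn twists and finite orbits}

\begin{theo}
Let $m\geq1$ and $g\geq g_0+1$. The vectors of $V_g(\C)$ fixed by $T_\gamma^m$ for every non separating curve $\gamma$ form the sum of the $V_B$ such that $\theta^m=1$ in $\C_B^0$.
\end{theo}
\dem These vectors form a subrepresentation, which contains the sum. For the other inclusion, apply Theorem \ref{branch} to $T_\gamma^m-1$, where $\gamma$ is the meridian of $\Sigma_{1,1}$.\fin

For $m=1$, the condition says that $B$ is Lagrangian, and this is the statement conjectured in [Ba].

We say that a modular category $\E$ has \emph{finite monodromy} if, for every $h$, the $T_\gamma$ generate a finite group of automorphisms of $L_\E^{\tens h}$.

\begin{theo}\label{finite}
For all sufficiently large $g$, the vectors of $V_g(\C)$ with finite orbit under the group generated by the $T_\gamma$ form the sum of the $V_B$ such that $\C_B^0$ has finite monodromy.
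\end{theo}
\dem If the $T_\gamma$ generate an infinite group on $L_\E^{\tens h}$, the same holds for all larger $h$. The set $\mathcal B$ is finite. So we can choose one $h$ for which this group is infinite for every $B\in\mathcal B$ such that $\C_B^0$ does not have finite monodromy.

Let $g\geq g_0+h$. The vectors with finite orbit form a subrepresentation $U$ on which the $T_\gamma$ generate a finite group, and $U$ contains the sum in question. Let $B\in\mathcal B(U)$. By Theorem \ref{branch}, a word in the twists of $\Sigma_{h,1}$ that acts trivially on $U$ acts trivially on $L_{\C_B^0}^{\tens h}$. The group generated there is therefore finite, and $\C_B^0$ has finite monodromy by the choice of $h$. Theorem \ref{branch}.(1) ends the proof.\fin

\section{Further questions}

\noindent{\bf Question 1 :} Our argument gives no control of $g_0$. For $\C(\mathfrak g,k)$, can one take $g_0$ independent of $k$? This would give the results of Section 5 in a fixed genus at all levels.

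\medskip

\noindent{\bf Question 2 :} Theorem \ref{johnson} is only an inclusion. It can be strict: an Ising category has class $2$, but its adjoint subcategory contains an object of twist $-1$, so Theorem \ref{kernel} excludes it. For $n\geq3$, on which nilpotent theories does $J_n$ act trivially?

\medskip

\noindent{\bf Question 3 :} Positivity of the dimensions was used in Lemma \ref{points}, and unitarity in the construction of the form $f$. What replaces Theorem \ref{branch} for modular categories that are not semisimple?

\vspace{1cm}
\noindent{\Large\bf References}
\begin{enumerate}
\item[{[AF]}] \textsc{J. E. Andersen, J. Fjelstad}: \emph{Reducibility of quantum representations of mapping class groups}, Lett. Math. Phys. {\bf91} (2010), 215--239.
\item[{[BK]}] \textsc{B. Bakalov, A. Kirillov Jr.}: \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.
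\item[{[Ba]}] \textsc{A. Barbar}: \emph{Automorphism-weighted ensembles from TQFT gravity}, arXiv:2511.04311.
\item[{[CNW]}] \textsc{L. Chang, S.-H. Ng, Y. Wang}: \emph{Modular fusion categories with trivial Torelli group actions}, arXiv:2608.04462.
\item[{[CST]}] \textsc{K. Coulembier, M. Stroi\'nski, D. Tubbenhauer}: \emph{Simple algebras and exact module categories}, arXiv:2501.06629.
\item[{[DMNO]}] \textsc{A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik}: \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. {\bf677} (2013), 135--177.
\item[{[DNO]}] \textsc{A. Davydov, D. Nikshych, V. Ostrik}: \emph{On the structure of the Witt group of braided fusion categories}, Selecta Math. {\bf19} (2013), 237--269.
\item[{[De]}] \textsc{P. Deligne}: \emph{Cat\'egories tensorielles}, Mosc. Math. J. {\bf2} (2002), 227--248.
\item[{[DGS]}] \textsc{R. Detcherry, P. Godfard, R. Santharoubane}: \emph{On the density and surjectivity of ${\rm SO}(3)$-Witten--Reshetikhin--Turaev quantum representations}, arXiv:2607.09633.
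\item[{[DT]}] \textsc{N. Dunfield, W. Thurston}: \emph{Finite covers of random 3-manifolds}, Invent. Math. {\bf166} (2006), 457--521.
\item[{[DS]}] \textsc{A. Dymarsky, A. Shapere}: \emph{Mass formula for topological boundary conditions from TQFT gravity}, arXiv:2602.00224.
\item[{[EVW]}] \textsc{J. Ellenberg, A. Venkatesh, C. Westerland}: \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. {\bf183} (2016), 729--786.
\item[{[FR]}] \textsc{M. Falk, R. Randell}: \emph{The lower central series of a fiber-type arrangement}, Invent. Math. {\bf82} (1985), 77--88.
\item[{[Ga]}] \textsc{T. Gannon}: \emph{Exotic quantum subgroups and extensions of affine Lie algebra VOAs, part I}, arXiv:2301.07287.
\item[{[GH]}] \textsc{S. Gervais, N. Habegger}: \emph{The topological IHX relation, pure braids, and the Torelli group}, Duke Math. J. {\bf112} (2002), 265--280.
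\item[{[Jo]}] \textsc{D. Johnson}: \emph{Homeomorphisms of a surface which act trivially on homology}, Proc. Amer. Math. Soc. {\bf75} (1979), 119--125.
\item[{[KO]}] \textsc{A. Kirillov Jr., V. Ostrik}: \emph{On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories}, Adv. Math. {\bf171} (2002), 183--227.
\item[{[KR]}] \textsc{L. Kong, I. Runkel}: \emph{Cardy algebras and sewing constraints, I}, Comm. Math. Phys. {\bf292} (2009), 871--912.
\item[{[LW]}] \textsc{M. Larsen, Z. Wang}: \emph{Density of the ${\rm SO}(3)$ TQFT representation of mapping class groups}, Comm. Math. Phys. {\bf260} (2005), 641--658.
\item[{[Li]}] \textsc{C. Livingston}: \emph{Stabilizing surface symmetries}, Michigan Math. J. {\bf32} (1985), 249--255.
\item[{[Ly]}] \textsc{V. Lyubashenko}: \emph{Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. {\bf172} (1995), 467--516.
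\item[{[Re]}] \textsc{A. Regev}: \emph{Existence of identities in $A\otimes B$}, Israel J. Math. {\bf11} (1972), 131--152.
\item[{[RR]}] \textsc{I. Romaidis, I. Runkel}: \emph{Mapping class group representations and Morita classes of algebras}, arXiv:2106.01454.
\item[{[Ro]}] \textsc{L. Rowen}: \emph{Ring theory}, Vol. II, Academic Press, 1988.
\item[{[Tu]}] \textsc{V. Turaev}: \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.
\end{enumerate}

\end{document}
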